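\documentclass[12pt]{amsart}
\usepackage{amssymb,enumerate}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\bir}{\dashrightarrow}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Div}{div}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{exa}[thm]{Example}

\title{Torsion and boundedness of generalised pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that torsion points are the only reason why abundance for generalised pairs can jump in families. If a dense set of fibres of a family of generalised lc pairs have good minimal models and the generic fibre does not, then some non-torsion section of $\Gm$ or of an abelian scheme becomes torsion at all these fibres over an open set.

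As an application we show that generalised lc models of dimension $d$ and fixed volume, defined over number fields of bounded degree, are embedded by a fixed multiple of their canonical divisor if and only if torsion is uniformly bounded on principally polarised abelian varieties of dimension $d-1$. Thus the boundedness conjecture disproved by Birkar and Hacon is, over such fields, equivalent to the torsion conjecture. For surfaces it is true.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Our ground field $k$ is algebraically closed of characteristic zero, and all divisors have rational coefficients.\\

\textbf{Generalised pairs in families.}
For usual pairs, lc models of fixed volume are bounded \cite{HMX18}, and recent work establishes abundance, effective Iitaka fibrations and the DCC of Iitaka volumes \cite{O26a,HLS26}. Generalised pairs are now known to have minimal models \cite{O26b}, but they lack these other properties. Birkar and Hacon \cite{BH22} found families in which a dense set of fibres have good minimal models while the generic fibre has none. They deduced that the DCC of Iitaka volumes, the existence of relative nef reductions, and the boundedness of generalised lc models all fail. Hacon and Jiang \cite{HJ25} showed that boundedness fails even for surfaces.

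The examples in \cite{BH22} come from a point of an elliptic curve moving through torsion points of growing order. This leaves open whether anything else can go wrong. We prove that in every dimension each such family is explained by a moving point of $\Gm$ or of an abelian variety.

\subsection{Setup}\label{setup}
\emph{Let $X\to T$ be a contraction of relative dimension $d$ onto a smooth variety, let $B$ be a boundary with $(X,\Supp B)$ log smooth over $T$, and let $M$ be a $\Q$-divisor. Call a closed point $t\in T$ \emph{good} if $M_t$ is nef and $(X_t,B_t+M_t)$ has a good minimal model. Call the generic fibre good if the geometric generic fibre has these two properties.}

\begin{thm}\label{t-main}
In the setup \ref{setup}, let $T'\subset T$ be a dense set of good points, and assume that the generic fibre is not good. Then there exist
\begin{itemize}
\item an \'etale morphism $T_1\to T$ from a variety,
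\item a group scheme $G\to T_1$ which is either $\Gm$ or an abelian scheme of relative dimension at most $d$, and
\item a section $\tau$ of $G$ of infinite order,
\end{itemize}
such that $\tau(t)$ is torsion for every $t\in T_1$ lying over $T'$. If $\kappa(K_{X_t}+B_t+M_t)>0$ for all $t\in T'$, then $d$ can be replaced by $d-1$.
\end{thm}

For the blowups of $\PP^2$ at nine points of a cubic curve studied in \cite[\S\S3--5]{BH22}, one can take $\tau$ to be the sum of the nine points.
\bigskip

\textbf{Boundedness over number fields.}
Let $\mathcal F_{glc}(d,p,v)$ denote the projective generalised lc pairs $(X,B+M)$ of dimension $d$ with nef part $M'$ such that $pB$ is integral, $pM'$ is Cartier, and $K_X+B+M$ is ample of volume $v$. For $k=\overline\Q$, let $\mathcal F_{glc}(d,p,v)_{\le e}$ consist of those for which all the data are defined over a number field of degree at most $e$. Consider the following statement.

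\medskip
\noindent $\mathrm{TC}(g)$: \emph{for each $e$, the order of a rational torsion point on a principally polarised abelian variety of dimension $g$ over a number field of degree at most $e$ is bounded.}
\medskip

By Zarhin's trick, $\mathrm{TC}(g)$ for all $g$ is the torsion conjecture for abelian varieties. Merel \cite{M96} proved $\mathrm{TC}(1)$. The cases $g\ge2$ are open.

\begin{thm}\label{t-bnd}
For $d\ge2$ the following are equivalent.
\begin{enumerate}[\rm(1)]
\item For all $p,v,e$ there is $m\in\N$ such that $m(K_X+B+M)$ is very ample for every $(X,B+M)\in\mathcal F_{glc}(d,p,v)_{\le e}$.
\item $\mathrm{TC}(d-1)$ holds.
\end{enumerate}
Moreover, the sets $\mathcal F_{glc}(d,p,v)_{\le e}$ are bounded for all $d,p,v,e$ if and only if the torsion conjecture holds.
\end{thm}

In particular $\mathcal F_{glc}(2,p,v)_{\le e}$ is bounded, in contrast with \cite{HJ25}. We also get specialisation theorems for abundance. The first two are unconditional in all dimensions.

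\begin{cor}\label{c-spec}
In the setup \ref{setup}, assume that the generic fibre is not good.
\begin{enumerate}[\rm(1)]
\item If $k=\overline\Q$ and $\dim T=1$, then the good points have bounded height. So only finitely many have a given degree.
\item If $k=\overline\Q_p$ and the family is defined over a finite extension $F$ of $\Q_p$, then the good points are nowhere dense in $T(F)$.
\item If $k=\overline\Q$ and $\mathrm{TC}(d)$ holds, then the good points of bounded degree are not Zariski dense.
\end{enumerate}
\end{cor}

Thus, granting the torsion conjecture, Questions (1), (2) and (6) of \cite[\S1.1]{BH22}, on good models, finite generation and Iitaka volumes, have positive answers for any dense set of good points of bounded degree. We do not claim a converse to Theorem \ref{t-main}: we do not show that torsion of $\tau(t)$ makes $t$ good.
\bigskip

\textbf{Earlier work and the proof.}
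Abundance for generalised pairs has been studied under extra hypotheses on $M$ or on the non-klt centres, see \cite{H21,LX23}, and up to numerical equivalence when $K_X+B$ is pseudo-effective \cite{LP20,O26c}. We make no such hypothesis. Instead we use the good fibres to supply the extension and non-vanishing theorems that are missing on the generic fibre. The difficulty is to get sections whose degree does not depend on the fibre.

In Section 4 we bound the degree needed to lift sections from a non-klt centre by the order of a group generated by $\PP^1$-links. The eigenvalues of this group give the sections of $\Gm$. This is modelled on Fujino's admissible sections \cite{F00} and Koll\'ar's theory of sources \cite[Chapter 4]{K13}, and uses \cite{FS23}. In Section 5 we treat the klt case by the method of pseudo-effective thresholds, as in \cite{DHP13}, together with Birkar's complements \cite{B19}. The abelian schemes appear there. We rely on four results from preprints of 2026, stated in Theorem \ref{t-input}.

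\section{Preliminaries}

This section fixes notation and states the results that we quote. Those proved over $\mathbb C$ hold over $k$ by the Lefschetz principle.

\subsection{Generalised pairs}
We follow \cite{BZ16,BH22}. The nef part of $(X,B+M)$ is a nef divisor $M'$ on a model $X'\to X$, and $a(E,X,B+M)$ is the generalised log discrepancy. We often denote a divisor, its pullbacks and its birational transforms by the same letter.

Every generalised lc pair has a crepant $\Q$-factorial generalised dlt model \cite[\S2]{FS23}. A \emph{stratum} of a generalised dlt pair $(Y,B+M)$ is $Y$ or one of its non-klt centres. A stratum $V$ is normal, and adjunction gives a generalised dlt pair with
$$K_V+B_V+M_V\sim_\Q(K_Y+B+M)|_V,$$
whose nef part is the restriction of $M'$. Its strata are the strata of $Y$ inside $V$, and the union of the proper ones is $\lfloor B_V\rfloor$.

\subsection{Minimal models}
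A \emph{weak lc model} of a projective generalised lc pair $(X,B+M)$ is a birational map $X\bir Y$ to a normal projective variety, extracting no divisor, such that $K_Y+B+M$ is nef and no log discrepancy decreases. It is a \emph{minimal model} if the log discrepancies of the contracted divisors increase, and it is \emph{good} if $K_Y+B+M$ is semi-ample. By the negativity lemma all weak lc models are crepant to each other, so if one is good then all are.

\begin{thm}\label{t-input}
The following hold for projective varieties.
\begin{enumerate}[\rm(1)]
\item \cite[Theorem 1.1]{O26b} A generalised lc pair has a minimal model if $K_X+B+M$ is pseudo-effective, and a Mori fibre space otherwise.
\item \cite{O26a} If $(X,B)$ is lc and $K_X+B$ is nef, then it is semi-ample.
\item \cite{O26c} If $(X,B)$ is klt, $K_X+B$ is pseudo-effective, and both $N$ and $K_X+B+N$ are nef, then $K_X+B+N$ is numerically equivalent to a semi-ample divisor.
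\item \cite[Corollary 1.5, Theorem 1.6]{HLS26}, see also \cite{O26d}. Given $d$ and a finite set $\Phi\subset\Q$, there is $p\in\N$ with the following property. Let $(X,B)$ be klt of dimension $d$ with coefficients in $\Phi$, and let $f\colon X\to Z$ be a contraction with $K_X+B\sim_\Q0/Z$. Then
$$p(K_X+B)\sim pf^*(K_Z+B_Z+M_Z),$$
where $B_Z$ is the discriminant and $p$ times the moduli b-divisor is b-Cartier.
\end{enumerate}
\end{thm}

\subsection{Fibrations}\label{ss-fib}
Let $(X,B+M)$ be generalised lc and $f\colon X\to Z$ a contraction with $K_X+B+M\sim_\Q0/Z$. By \cite{Fil20} and \cite[\S2]{FS23} there is a generalised lc pair on $Z$ with $K_X+B+M\sim_\Q f^*(K_Z+B_Z+M_Z)$ and
\begin{equation}\label{e-cbf}
a(F,Z,B_Z+M_Z)=\min_E\, a(E,X,B+M)/e_E,
\end{equation}
where $E$ runs over the divisors over $X$ whose valuation restricts to a positive multiple $e_E\,\mathrm{ord}_F$.

We also use the following standard consequence of flattening and Zariski's lemma. A nef divisor that is $\Q$-linearly trivial on the generic fibre of a contraction of projective varieties is, up to $\sim_\Q$ and birational modification of both varieties, the pullback of a nef divisor on the base.

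\subsection{$\PP^1$-links}\label{ss-link}
Let $(X,B+M)$ be generalised dlt and $f\colon X\to Z$ a contraction with $K_X+B+M\sim_\Q0/Z$. Two non-klt centres are \emph{directly linked} if they lie in a stratum $V$ with the following properties. All three have the same image in $Z$. Over a dense open subset of that image, $V$ is crepant birational to a generalised plt $\PP^1$-fibration whose only non-klt centres are two sections, and these correspond to the given centres.

By \cite[Theorem 1.4]{FS23}, any two strata that are minimal among those meeting a given fibre of $f$ are joined by a chain of direct links. In particular they have the same dimension and the same image.

\subsection{Specialisation}\label{ss-spec}
Fix a variety $T$, a dense set $T'$ of closed points, and an algebraic closure $\KK$ of $k(T)$. Any finite collection of varieties, maps and divisors over $\KK$ spreads out over a variety $T_1$ which is \'etale over $T$. A statement holds for \emph{almost all $t$} if it holds at all points over $T'$ of some such $T_1$. These points are dense in $T_1$.

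After shrinking $T_1$, the following pass to the fibres: types of singularities, strata, contractions, ampleness, semi-ampleness and pseudo-effectivity. The cohomology and the direct images of any given coherent sheaf commute with this passage. We do not assume this for nefness or $\Q$-factoriality.

A generalised pair over $\KK$ is \emph{admissible} if $M'_t$ is nef for almost all $t$. It is \emph{fibrewise good} if in addition almost all its fibres have good minimal models. Consider the following condition on $T'$.

\medskip
\noindent$(\mathrm T_g)$: \emph{if $G$ is $\Gm$ or an abelian variety of dimension at most $g$ over $\KK$, and $\tau\in G(\KK)$ is such that $\tau_t$ is torsion for almost all $t$, then $\tau$ is torsion.}
\medskip

We will prove Theorem \ref{t-main} in the following form.

\begin{thm}\label{t-core}
Let $(X,B+M)$ be a fibrewise good projective generalised lc pair of dimension $d$ over $\KK$. Assume that $(\mathrm T_d)$ holds, or that $(\mathrm T_{d-1})$ holds and $\kappa(K_{X_t}+B_t+M_t)>0$ for almost all $t$. Then $(X,B+M)$ has a good minimal model.
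\end{thm}

\section{Specialisation of minimal models}

Here we show that a minimal model of the generic fibre stays minimal on almost all fibres. The proof bounds the degree of a fibre of an extremal contraction. It combines a classical argument of Fujita on top cohomology with the cutting of non-klt centres of Angehrn and Siu.

\begin{prop}\label{p-nef}
Let $(Y,B+M)$ be an admissible projective $\Q$-factorial generalised dlt pair over $\KK$. If $L=K_Y+B+M$ is nef, then $L_t$ is nef for almost all $t$.
\end{prop}
\begin{proof}
\emph{Step 1.}
Let $d=\dim Y$, let $H$ be very ample and $rL$ Cartier, and put $a_0=r(d+1)+1$. Choose $b\in\N$ with $(b-d-1)H-aL$ ample for all $a\in[0,a_0]$.

Subvarieties of fibres with degree at most $b^{d^2}H^d$ are parametrised by a finite type part of the relative Hilbert scheme. Shrink the base so that all components of this part dominate it. Each such subvariety $V$ is then a specialisation of one on which $L$ is nef. By semi-continuity $L_t|_V$ is pseudo-effective.

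Suppose $L_t$ is not nef, and drop $t$ from the notation. Since $Y$ is klt and $M'$ is nef, for every rational $\delta>0$ there is a klt pair $(Y,\Delta)$ with $K_Y+\Delta\sim_\Q L+\delta H$. So there are an extremal contraction $g\colon Y\to Z$ and $\delta_0\in(0,1]$ such that $-(L+\delta H)$ is ample$/Z$ for $0\le\delta\le\delta_0$. Among all components of fibres of $g$, pick one of the largest dimension $e$, say $F$. Since $L|_F$ is not pseudo-effective, it suffices to prove that $\deg F\le b^{d^2}H^d$.

Consider triples $(V,\Delta,F_V)$ where $V$ is the normalisation of a subvariety of $Y$, the subvariety $F_V\subseteq V$ maps onto $F$, the pair $(V,\Delta)$ is klt at the generic point $\eta$ of $F_V$, and
$$K_V+\Delta\sim_\Q aL+\delta H,\qquad a\ge1,\quad 0\le\delta<\delta_0 .$$
We have such a triple with $V=Y$.\\

\emph{Step 2.}
We claim that $a\le a_0$ for every triple. Otherwise $jrL-(K_V+\Delta)$ is ample$/Z$ for $1\le j\le e+1$. Nadel vanishing gives $R^eg_*(\mathcal J(V,\Delta)\otimes\OO_V(jrL))=0$. Let $\pi\colon F'\to F_V$ be a resolution. The cokernel of $\mathcal J(V,\Delta)\to\pi_*\OO_{F'}$ has support of dimension $<e$, and $R^eg_*$ is right exact by the choice of $e$. Hence $H^e(F_V,\pi_*\OO_{F'}(jrL))=0$.

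For $i>0$ the support of $R^i\pi_*\OO_{F'}$ has dimension $<e-i$, so $H^e(F',jrL)=0$. The lower cohomology vanishes because $-L$ is nef and big on $F'$. So the polynomial $\chi(F',jrL)$, of degree $e$ in $j$, has $e+1$ roots. This is impossible.\\

\emph{Step 3.}
Take a triple with $V\ne F_V$ and $\deg V\le b^{d^2}H^d$. By Step 1 there is $0\le\Theta\sim_\Q L+\epsilon H$ on $V$, where $\epsilon>0$ and $\delta+a_0\epsilon<\delta_0$. It is negative on the curves in $F_V$, so it contains $F_V$. Let $c$ be its lc threshold at $\eta$ with respect to $(V,\Delta)$. By Step 2, $a+c\le a_0$.

Let $W$ be the minimal non-klt centre of $(V,\Delta+c\Theta)$ through $\eta$. Decrease $c$ slightly and add a small multiple of a general divisor in $|lH|$, $l\gg0$, containing $W$. We get a pair $(V,\Delta')$ which is lc at $\eta$, has $W$ as its only non-klt centre through $\eta$, and satisfies $K_V+\Delta'\sim_\Q a'L+\delta'H$ with $1\le a'\le a_0$ and $\delta'<\delta_0$.

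By Nadel vanishing and Castelnuovo--Mumford regularity, $\mathcal J(V,\Delta')\otimes\OO_V(bH)$ is globally generated. As $W$ is a component of its zero set, $\deg W\le b^d\deg V$. Subadjunction \cite[Theorem 1.1]{FH23} gives a generalised pair on the normalisation of $W$ which is generalised klt over $\eta$. Adding a small multiple of $H$ turns it into a usual pair, hence gives a new triple. After at most $d$ such steps we reach $V=F_V$, so $\deg F\le b^{d^2}H^d$.
\end{proof}

\begin{cor}\label{c-model}
A fibrewise good projective generalised lc pair over $\KK$ has a minimal model $(Y,B+M)$. On any minimal model, $K_{Y_t}+B_t+M_t$ is semi-ample for almost all $t$.
\end{cor}
\begin{proof}
A Mori fibre space would specialise, so a minimal model exists by Theorem \ref{t-input}(1). Apply Proposition \ref{p-nef} to a $\Q$-factorial generalised dlt model of it. Then $Y_t$ is a minimal model of the given fibre for almost all $t$, hence a good one.
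\end{proof}

\section{Lifting sections from non-klt centres}

In this section we prove Theorem \ref{t-core} up to non-vanishing in the klt case. Until \S\ref{ss-generic} we work with one projective generalised dlt pair $(Y,B+M)$ over $k$ such that $L=K_Y+B+M$ is semi-ample. Fix $r\ge2$ with $rL$ Cartier.

\subsection{Cones over the strata}\label{ss-cones}
For a stratum $V$ put
$$R(V)=\bigoplus_{m\ge0}H^0(V,mrL),\qquad P_V=\Spec_V\bigoplus_{m\in\mathbb Z}\OO_V(mrL),$$
and let $C(V)$ be $\Spec R(V)$ without its vertex. The natural map $h_V\colon P_V\to C(V)$ is a $\Gm$-equivariant contraction, and $R(V)_m$ is the space of functions of weight $m$ on $C(V)$. With the data pulled back from $V$, the $\Gm$-torsor $P_V$ is generalised dlt with $\Q$-linearly trivial generalised log canonical divisor.

For $W\subseteq V$ we have a finite map $C(W)\to C(V)$. Write $C=C(Y)$, and call the image $c(V)\subseteq C$ of $C(V)$ a \emph{centre}. A \emph{branch} at a closed point $z\in C$ is a pair $(V,y)$ with $y\in C(V)$ over $z$. Write $(W,x)\le(V,y)$ if $W\subseteq V$ and $x\mapsto y$.

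Choose a connected \'etale neighbourhood $C'$ of $z$ such that, for all $V$, each connected component of $C(V)\times_CC'$ has exactly one point over $z$. Then the branches at $z$ are the strata of $P_Y\times_CC'$, ordered by inclusion. So \S\ref{ss-link} applies to the minimal branches.

\begin{lem}\label{l-centres}
There is a smallest centre $c_z$ containing $z$. It is unibranch at $z$, and $c(W)=c_z$ for every minimal branch $(W,x)$ at $z$.
\end{lem}
\begin{proof}
The minimal branches have a common image $c'\subseteq C'$. Let $c_z$ be the closure of the image of $c'$ in $C$. Every branch contains a minimal one, so its image contains $c'$. Each component of $c_z\times_CC'$ is the image of a branch and has the dimension of $c'$, so it equals $c'$.
\end{proof}

Let $\Sigma_V$ be the disjoint union of the $C(W)$ for the minimal strata $W\subseteq V$. Call $V$ a \emph{link} if every component of $\Sigma_V$ dominates $C(V)$ and $\Sigma_V\to C(V)$ has degree two. Its covering involution, extended by the identity, is a $\Gm$-equivariant automorphism $\iota_V$ of $\Sigma_Y$. Let $\Gamma$ be the group generated by the $\iota_V$ for the links $V\ne Y$. Note that this definition only uses semi-ampleness of $L$ on the proper strata.

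\begin{lem}\label{l-group}
The group $\Gamma$ is finite. If $W$ is a minimal stratum, then $c(W)$ is a minimal centre and $C(W)\to c(W)$ has degree at most $\max\{2,|\Gamma|\}$.
\end{lem}
\begin{proof}
The reduced scheme $\Sigma_Y$ is finite over $C$ and $\Gamma$ acts over $C$, so $\Gamma$ is finite. Every branch $(W,x)$ is minimal. So $c(W)=c_z$ for all $z\in c(W)$, and this centre is minimal.

Let $z\in c(W)$ be general. Any two branches $(W,x)$ and $(W,x')$ at $z$ are joined by a chain of direct links. The members of the chain have the same dimension, so they are minimal branches. Let $(W_1,x_1)$ and $(W_2,x_2)$ be consecutive members, linked inside $(V,y)$.

Every stratum inside $V$ has centre $c(W)$, so all the maps between their cones are surjective. It follows that $W_1$ and $W_2$ are minimal strata. It also follows that every branch below $(V,y)$ dominates the image of $(V,y)$ in $C'$. By the definition of a direct link there are just two such branches. Hence $x_1,x_2$ are the only points of $\Sigma_V$ over $y$. As $z$ is general, $V$ is a link and $\iota_V(x_1)=x_2$.

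If $V=Y$ occurs, then $\Sigma_Y\to C$ has degree two. Otherwise the points of $C(W)$ over $z$ lie in one $\Gamma$-orbit.
\end{proof}

\subsection{Extension of sections}
We first extend sections from a vertical boundary, keeping their degree.

\begin{lem}\label{l-vertical}
Let $V$ be a stratum, $S=\lfloor B_V\rfloor$, and $b_V\subseteq C(V)$ the union of the images of $C(W)$ for the strata $W\subseteq S$. Assume $b_V\ne C(V)$. Let $\phi$ be a function on the closed points of $b_V$ whose pullback to each such $C(W)$ is regular of weight $m\ge1$. Then $\phi$ is the restriction of an element of $R(V)_m$.
\end{lem}
\begin{proof}
By \S\ref{ss-fib}, $C(V)$ carries a generalised lc structure with non-klt locus $b_V$. Take a log resolution $\pi$ to which the nef part descends, and write the crepant boundary as $E+\Delta$, where $E$ is the part with coefficient one. By Kawamata--Viehweg vanishing, $\OO_{C(V)}\to\pi_*\OO_E(\lceil-\Delta\rceil)$ is onto. Hence $\OO_{b_V}=\pi_*\OO_E$ and $b_V$ is semi-normal. The graph of $\phi$ is closed, and is finite and bijective over $b_V$. So $\phi$ is regular.

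Let $f\colon V\to Z=\operatorname{Proj}R(V)$. The map $C(V)\to Z$ is affine, and the weight $m$ part of the direct image of the ideal of $b_V$ is $\mathcal G=f_*\OO_V(mrL-S)$. It remains to show that $H^1(Z,\mathcal G)=0$.

We can assume $mrL$ is trivial on the generic fibre of $f$, as otherwise $\mathcal G=0$. Then $mrL|_V\sim f^*D$ for a $\Q$-Cartier divisor $D\sim_\Q mrA$, where $A=K_Z+B_Z+M_Z$ is ample. A local section of $\mathcal G$ is a function $u\in k(Z)$ with $f^*(\Div u+D)\ge S$. Since $f^*D$ is Cartier, this means that
$$\mathrm{ord}_Ef^*(\Div u+D)+a(E,V,B_V+M_V)>0$$
for all divisors $E$ over the open set considered. Horizontal $E$ impose no condition because $S$ is vertical. By \eqref{e-cbf}, on a high log resolution $\rho\colon Z'\to Z$ we therefore have
$$\mathcal G=\rho_*\OO_{Z'}(\lceil\rho^*D-B_{Z'}\rceil).$$
Now $\rho^*D-B_{Z'}-K_{Z'}\sim_\Q(mr-1)\rho^*A+M_{Z'}$ is nef and big, and Kawamata--Viehweg vanishing applies.
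\end{proof}

\begin{prop}\label{p-lift}
Let $W$ be a minimal stratum and $n$ the degree of $C(W)\to c(W)$. If $R(W)_m\ne0$ for some $m\ge1$, then $R(Y)_{nm}\to R(W)_{nm}$ is non-zero.
\end{prop}
\begin{proof}
We construct a function $\phi$ on the centres, in order of dimension, which is regular of weight $nm$ on the normalisation of each. By Lemma \ref{l-centres} the minimal centres are disjoint and their normalisation maps are bijective. On $c(W)$ let $\phi$ be the norm of a non-zero element of $R(W)_m$. On the other minimal centres put $\phi=0$.

Let $c$ be the next centre and $b$ the union of the centres strictly inside it. By Lemma \ref{l-centres}, $c$ meets the centres already treated exactly in $b$, and the normalisation $c^\nu\to c$ is bijective over $c\setminus b$. Choose a stratum $V$ which is minimal subject to $c(V)=c$. Then $b_V$ maps into $b$. Conversely, if $y\in C(V)$ lies over $b$, then the branch $(V,y)$ is not minimal by Lemma \ref{l-centres}, so $y\in b_V$.

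Lemma \ref{l-vertical} gives $\psi\in R(V)_{nm}$ which agrees with $\phi$ on $b_V$. Take its trace to $c^\nu$ and divide by the degree of $C(V)\to c^\nu$. The value of this function at a point is a weighted average of the values of $\psi$ on the fibre. So it agrees with $\phi$ over $b$, and it extends $\phi$ to $c$. The last centre is the normal variety $C$, where we obtain the required element of $R(Y)_{nm}$.
\end{proof}

\subsection{The generic fibre}\label{ss-generic}
We return to the notation of \S\ref{ss-spec}.

\begin{prop}\label{p-bpf}
Assume $(\mathrm T_{d-1})$, and Theorem \ref{t-core} in dimension $<d$. Let $(Y,B+M)$ be an admissible projective $\Q$-factorial generalised dlt pair of dimension $d$ over $\KK$. Assume that $L=K_Y+B+M$ is nef and $L_t$ is semi-ample for almost all $t$. If $\lfloor B\rfloor\ne0$ or $\kappa(L)\ge0$, then $L$ is semi-ample.
\end{prop}
\begin{proof}
\emph{Step 1.}
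We show that the stable base locus $\mathbf B$ of $L$ contains no proper stratum. The proper strata are fibrewise good, so $L$ is semi-ample on each of them by induction. Thus their cones and the group $\Gamma$ of \S\ref{ss-cones} are defined over $\KK$. The cones, the links and their involutions specialise to those of $Y_t$.

The group $\Gamma$ acts faithfully on the finitely generated graded ring $\prod_WR(W)$, where $W$ runs over the minimal strata. So it is a finitely generated linear group. Let $\gamma\in\Gamma$. By Lemma \ref{l-group}, $\gamma_t$ has finite order for almost all $t$. Applying $(\mathrm T_{d-1})$ to $\Gm$, we see that the eigenvalues of $\gamma$ are roots of unity. Some power of $\gamma$ is then unipotent with specialisations of finite order, so it is trivial. By Schur's theorem on torsion linear groups, $\Gamma$ is finite. Hence the group of $Y_t$ has order at most $|\Gamma|$ for almost all $t$.

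Let $W$ be a minimal stratum, choose $m\ge1$ with $R(W)_m\ne0$, and put $n=\max\{2,|\Gamma|\}!$. By Lemma \ref{l-group} and Proposition \ref{p-lift},
$$H^0(Y_t,nmrL_t)\to H^0(W_t,nmrL_t)$$
is non-zero for almost all $t$. The multiple does not depend on $t$, so the same map is non-zero over $\KK$. Thus $W\not\subseteq\mathbf B$. In particular $\kappa(L)\ge0$ under either hypothesis.\\

\emph{Step 2.}
Suppose $\mathbf B\ne\emptyset$. Choose $l$ such that $|lL|$ has base locus $\mathbf B$, and let $D$ be the sum of $d+1$ general members. Then $(Y,B+D+M)$ is generalised lc outside $\mathbf B$, and is not generalised lc at any point of $\mathbf B$. By Step 1, $D$ contains no stratum. So the generalised lc threshold $c$ of $D$ lies in $(0,1)$, and $(Y,B+cD+M)$ has a non-klt centre inside $\mathbf B$.

As $K_Y+B+cD+M$ is $\Q$-linearly a positive multiple of $L$, Step 1 applies to a $\Q$-factorial generalised dlt model of this pair. That model has a stratum in the stable base locus, a contradiction.
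\end{proof}

\section{Non-vanishing and abundance}

In this section we deal with the klt case and finish the proof of Theorem \ref{t-main}.

\subsection{Preparations}
Sections of bounded degree will come from complements, pulled back from the base of a fibration as in \cite[\S6]{B19}.

\begin{lem}\label{l-compl}
Given $d$ and a finite set $\Phi\subset\Q$, there is $n\in\N$ with the following property. Let $(X,B+\Theta)$ be a projective klt pair of dimension at most $d$, where $B,\Theta\ge0$, the coefficients of $B$ are in $\Phi$, and $K_X+B+\Theta\sim_\Q0$. Then $nB$ is integral and $h^0(-n(K_X+B))\ne0$.
\end{lem}
\begin{proof}
Take a small $\Q$-factorialisation, and then a good minimal model of $(X,B+(1+\epsilon)\Theta)$, using Theorem \ref{t-input}(1),(2). This does not change the sections in question. So we can assume $-(K_X+B)$ is semi-ample, defining $f\colon X\to Z$. Apply Theorem \ref{t-input}(4), with $pB$ integral. If $Z$ is a point we are done. Otherwise $(Z,B_Z+M_Z)$ is generalised klt and $-(K_Z+B_Z+M_Z)$ is ample, so $Z$ is of Fano type.

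Let $\beta$ be the coefficient of a prime divisor $D$ in $B_Z$, and $l$ the multiplicity in $f^*D$ of a component dominating $D$. Since $p(K_X+B)$ and $p(K_Z+M_Z)$ are integral, $pl\beta\in\mathbb Z$. Also $0<1-\beta\le1/l$, by definition of the discriminant. So $\beta=1-\frac{j}{pl}$ with $1\le j\le p$.

By \cite[Theorem 1.10]{B19} there is a bounded $n$, which we take divisible by $p$, with $n(K_Z+B_Z^++M_Z)\sim0$ for some $B_Z^+\ge B_Z$. Then $-n(K_X+B)\sim nf^*(B_Z^+-B_Z)\ge0$.
\end{proof}

\begin{lem}\label{l-base}
Let $(Y,B+M)$ be an admissible projective generalised klt pair over $\KK$, and $Y\to Z$ a contraction with $K_Y+B+M\sim_\Q0/Z$. Then $(Z,B_Z+M_Z)$ is admissible.
\end{lem}
\begin{proof}
By \cite{AK00} there is an equidimensional toroidal model $f\colon(Y',\Sigma_{Y'})\to(Z',\Sigma_{Z'})$ with $Z'$ smooth, such that the nef part descends to $Y'$ and the crepant boundary $B'$ is supported in $\Sigma_{Y'}$. This model and its discriminant $B_{Z'}$ specialise. So it suffices to show that, for any such model over any ground field, the moduli b-divisor descends to $Z'$. Then $(M_{Z'})_t$ is nef by \S\ref{ss-fib} applied to $Y_t\to Z_t$.

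By equidimensionality, $B'+f^*(\Sigma_{Z'}-B_{Z'})\le\Sigma_{Y'}$. Let $E$, $F$ and $e_E$ be as in \eqref{e-cbf}. The log forms on $Z'$ pull back to a subbundle of those on $Y'$, so $a(E,Y',\Sigma_{Y'})\ge e_E\,a(F,Z',\Sigma_{Z'})$. Together these give $a(E,Y',B')\ge e_E\,a(F,Z',B_{Z'})$, that is,
$$a(F,Z,B_Z+M_Z)\ge a(F,Z',B_{Z'}).$$
The opposite inequality follows from the negativity lemma, as the moduli b-divisor is b-nef. Equality for all $F$ means that it descends to $Z'$.
\end{proof}

\subsection{The klt case}

\begin{prop}\label{p-nonvan}
Assume $(\mathrm T_{d-1})$, and Theorem \ref{t-core} in dimension $<d$. Let $(Y,B+M)$ be an admissible projective $\Q$-factorial generalised klt pair of dimension $d$ over $\KK$. Assume that $L=K_Y+B+M$ is nef and $L_t$ is semi-ample for almost all $t$. If $L\equiv0$, assume also $(\mathrm T_d)$. Then $\kappa(L)\ge0$.
\end{prop}
\begin{proof}
\emph{Step 1.}
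Adding $L$ to the nef part doubles $L$. So we can assume that $M'-\frac12L$ is nef, over $\KK$ and on almost all fibres. Put $N_s=K_Y+B+sM$. The pairs $(Y,B+sM)$ are generalised klt for $0\le s\le1$. Let $\lambda\in[0,1]$ be the least $s\ge0$ for which $N_s$ is pseudo-effective.

The number $\lambda$ is rational. Indeed, for $0\le s<\lambda$ an MMP on $N_s$ ends with a Mori fibre space \cite[Lemma 4.4]{BZ16}, on whose fibres $N_{s'}\equiv0$ for some rational $s'\in(s,\lambda]$. If $s$ is close to $\lambda$, then $s'=\lambda$ by the ACC for generalised lc thresholds and the global ACC \cite[Theorems 1.5, 1.6]{BZ16}.\\

\emph{Step 2.}
We show that $(Y,B+sM)$ is fibrewise good for rational $s\in[\lambda,1]$. We can assume $\lambda<1$. Let $F$ be a general fibre of the contraction defined by $L_t$. In $L=N_\lambda+(1-\lambda)M$ both terms are pseudo-effective, so both are numerically trivial on $F$. Hence $K_F+B_F\sim_\Q0$ and $M|_F\sim_\Q0$.

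The nef divisor $M'_t$ is at most the pullback of $M_t$, so it is $\Q$-linearly trivial on the generic fibre. By \S\ref{ss-fib} it is birationally the pullback of a nef divisor on the base. That divisor is big, because $M'_t-\frac12L_t$ is nef. So there is $0\le\Theta\sim_\Q sM_t$ with $(Y_t,B_t+\Theta)$ klt. This pair has a good minimal model by Theorem \ref{t-input}(1),(2), which proves the claim. For later use, note that the irregularity of $F$ is at most $\dim F$ by \cite[Theorem 0.1]{A05}.\\

\emph{Step 3.}
Assume $\lambda>0$. Let $Y_1$ be a minimal model of $(Y,B+\lambda M)$, made $\Q$-factorial by a small modification. We show that $N_\lambda$ is semi-ample on $Y_1$. It is so on almost all fibres, by Step 2 and Corollary \ref{c-model}.

The log discrepancies of the divisors contracted by $Y\bir Y_1$ increase strictly. So $N_s$ is not pseudo-effective on $Y_1$ for $s<\lambda$ close to $\lambda$. Equivalently, $K_{Y_1}+B+aN_\lambda$ is not pseudo-effective for $a\gg0$. An MMP on this divisor ends with a Mori fibre space $Y_2\to Z_2$. By boundedness of the length of extremal rays, $N_\lambda$ is trivial on each step and $N_\lambda\sim_\Q0/Z_2$. By Lemma \ref{l-base} the induced pair on $Z_2$ is fibrewise good. By induction $N_\lambda$ is semi-ample. If $\lambda=1$ we are done.

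From now on $\lambda<1$. In the next two steps we find a resolution $W\to Y$, a semi-ample divisor $P$ on $W$ and $\theta>0$ such that
\begin{equation}\label{e-compare}
L-\theta P\quad\text{and}\quad P-\theta L\quad\text{are pseudo-effective.}
\end{equation}
For this it suffices to find a divisor $N$ on $Y$ which satisfies \eqref{e-compare} in place of $P$ and has a numerically semi-ample minimal model. Indeed, let $P$ be the semi-ample divisor pulled back from that model. Then $N-P$ is pseudo-effective. Also $P-\theta L$ is pseudo-effective: push $N-\theta L$ forward to the model, pull it back, and apply the negativity lemma to the nef divisor $L$.\\

\emph{Step 4.}
Assume $0<\lambda<1$, and let $g\colon Y_1\to Z_1$ be the contraction defined by $N_\lambda$. With $\Theta$ as in Step 2, the pair $(Y_{1,t},B_t+\Theta)$ is klt, and its log canonical divisor is $\Q$-linearly trivial over $Z_{1,t}$. By Lemma \ref{l-compl}, $-n(K_{Y_{1,t}}+B_t)$ has a section on the general fibres of $g_t$, where $n$ does not depend on $t$. Hence $g_*\OO_{Y_1}(-n(K_{Y_1}+B))\ne0$.

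So $\kappa(M+aN_\lambda)\ge0$ on $Y_1$ for $a\gg0$. The same holds on $Y$ after increasing $a$, because there $N_\lambda$ is $\Q$-linearly equivalent to an effective divisor containing all the divisors contracted by $Y\bir Y_1$. Thus $\kappa(N_s)\ge0$ for some rational $s\in(\lambda,1)$. By Step 2, Corollary \ref{c-model} and Proposition \ref{p-bpf}, $N_s$ has a good minimal model. Now $L-N_s=(1-s)M$, and $N_s$ is a positive combination of $L$ and $N_\lambda$. So we can take $N=N_s$.\\

\emph{Step 5.}
Assume $\lambda=0$, and put $N=K_Y+B+aL$ with $a\gg0$. An MMP on $N$ with scaling of an ample divisor is $L$-trivial. It terminates, by Theorem \ref{t-input}(1) and \cite[Theorem 4.1]{HL22}. On the resulting model $N$ is numerically semi-ample by Theorem \ref{t-input}(3). Both $N-aL$ and $(a+1)L-N$ are pseudo-effective, as required.\\

\emph{Step 6.}
Let $\phi\colon W\to Z$ be the contraction defined by $P$, and let $Z^0\subseteq Z$ be a smooth open set over which $\phi$ is smooth. By \eqref{e-compare}, $L$ is numerically trivial on the fibres over $Z^0$. For the same reason, $\phi_t$ and the contraction of $W_t$ defined by $L_t$ have the same general fibres.

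Fix a fibre $F$ of $\phi$ over a $\KK$-point of $Z^0$. By Step 2, $\dim\Pic^0(F)\le\dim F$, and $\dim F<d$ unless $L\equiv0$. A multiple of $L|_F$ is a point of $\Pic^0(F)$. Its specialisations are torsion because $L_t$ is semi-ample. So by our assumptions $nL|_F\sim0$ for some $n$ with $nL$ Cartier.

For almost all $t$, the divisor $nL_t$ defines a torsion section of the relative Picard scheme over $Z^0_t$ which vanishes at one point. In characteristic zero such a section vanishes identically. These fibres are dense in the total family, so $nL$ is trivial on the generic fibre of $\phi$. By \S\ref{ss-fib}, $L$ is birationally the pullback of a nef divisor on the base. That divisor is big by \eqref{e-compare}, so $\kappa(L)\ge0$.
\end{proof}

\subsection{Proofs of \ref{t-core} and \ref{t-main}}

\begin{proof}[Proof of Theorem \ref{t-core}]
We use induction on $d$, the case $d=0$ being trivial. Let $(Y,B_Y+M_Y)$ be a $\Q$-factorial generalised dlt model of a minimal model given by Corollary \ref{c-model}, and put $L=K_Y+B_Y+M_Y$. If the fibres have positive Kodaira dimension, then $L\not\equiv0$. Either $\lfloor B_Y\rfloor\ne0$, or $\kappa(L)\ge0$ by Proposition \ref{p-nonvan}. In both cases $L$ is semi-ample by Proposition \ref{p-bpf}.
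\end{proof}

\begin{proof}[Proof of Theorem \ref{t-main}]
Since $M$ is nef on some fibre, it is nef on the geometric generic fibre. That fibre is therefore a fibrewise good generalised lc pair without a good minimal model. By Theorem \ref{t-core}, $(\mathrm T_d)$ fails, and $(\mathrm T_{d-1})$ fails if the fibres have positive Kodaira dimension. Spread out a point $\tau\in G(\KK)$ which violates the condition.
\end{proof}

\section{Generalised lc models over number fields}

This section contains the arithmetic applications. We take $k=\overline\Q$ unless stated otherwise.

\subsection{Examples}
Let $(A,\Theta)$ be a principally polarised abelian variety of dimension $g\ge1$ over a number field, and let $P\in\Pic^0(A)$ be a rational point of order $n$. Both examples are defined over that field. They extend those of \cite[\S\S5.2--5.3]{BH22}.

\begin{exa}\label{e-cone}
Let $S=\PP_A(\OO\oplus\OO(\Theta))$ with tautological divisor $H$, and let $S\to U$ contract the section $A$ on which $H$ is trivial. Then $K_S+A\sim-H$. Taking $M'=2H+P$ gives $(U,M)\in\mathcal F_{glc}(g+1,1,g!)$. The pullback of $K_U+M$ restricts to $P$ on $A$. So the Cartier index of $K_U+M$ is divisible by $n$.
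\end{exa}

\begin{exa}\label{e-fano}
Let $X=\PP_A(\OO\oplus P)$. There is a contraction $f\colon X\to\PP^1$ with $-K_X\sim_\Q\frac2nf^*\OO(1)$. Let $S=\PP_X(\OO\oplus\OO(\Theta-K_X))$, with $X$ embedded as the negative section. The divisor $-(K_S+X)$ is semi-ample and big. It defines a contraction $S\to U$ onto an lc Fano variety, which contracts exactly the fibres of $f$.

Taking $M'=-2(K_S+X)$ gives $(U,M)\in\mathcal F_{glc}(g+2,1,v)$, where $v$ depends only on $g$. The image of $X$ is a curve of anti-canonical degree $2/n$, so the Cartier index of $K_U$ is at least $n/2$. By the argument of \cite[\S5.3]{BH22}, this index is bounded in any bounded family of lc varieties.
\end{exa}

\subsection{Parameters of bounded degree}
Given a family $(\mathcal X,\mathcal B),\mathcal M\to T$ as in \ref{setup} and $q\in\N$, say that $t$ \emph{represents} $(X,B+M)$ if there is a birational map $\mathcal X_t\bir X$, extracting no divisor, such that
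\begin{itemize}
\item $\mathcal B_t$ is the birational transform of $B$ plus the reduced exceptional divisor, and
\item the nef part descends to a divisor $\overline M$ on $\mathcal X_t$ with $q\overline M\sim q\mathcal M_t$.
\end{itemize}
If $(X,B+M)\in\mathcal F_{glc}(d,p,v)$, then $X$ is a weak lc model of the fibre, so $t$ is good. Below we allow $T$ to have finitely many components.

\begin{lem}\label{l-degree}
Given $d,p,v,e$, there are a family defined over a number field and $q\in\N$ such that each member of $\mathcal F_{glc}(d,p,v)_{\le e}$ is represented by a point of bounded degree.
\end{lem}
\begin{proof}
Without the bound on the degree, this is the birational boundedness of \cite[Proposition 5.2, Lemma 2.17]{B21}, in the form used in \cite[\S\S5.1, 6.4, 6.5]{BH22}. After a finite base change, and taking finitely many copies of $T$, we can require in the definition that the exceptional divisor is $\mathcal E_t$ for a fixed $\mathcal E\le\lfloor\mathcal B\rfloor$.

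By \cite[Theorem 1.3]{BZ16} there is a fixed multiple $n$ of $pq$ such that $|n(K_X+B+M)|$ is always birational. Stratify $T$ so that $H^0(n(K_{\mathcal X_t}+\mathcal B_t+\mathcal M_t))$ forms a vector bundle, and replace $T$ by its frame bundle. Keeping only the relevant strata, each $t$ now gives a map $\phi_t\colon\mathcal X_t\bir\PP^N$ which is birational onto its image. Let all these data be defined over a number field $F_0$.

Write $t\approx u$ if $\phi_t$ and $\phi_u$ have the same image and $\phi_u^{-1}\phi_t$ has these two properties:
\begin{itemize}
\item it matches the prime divisors outside $\mathcal E_t$ with those outside $\mathcal E_u$, preserving their coefficients in $\mathcal B$;
\item $q\mathcal M_t$ and $q\mathcal M_u$ become linearly equivalent on a common resolution.
\end{itemize}
This equivalence relation is constructible. Indeed, over a subvariety of $T\times T$ we can resolve the map generically and spread out. The first property is then constant on an open set, and the second is closed there by the seesaw theorem. If $t$ represents $(X,B+M)$ and $u\approx t$, then $u$ represents it too.

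Let $(X,B+M)$ be defined over a field $F\supseteq F_0$ of bounded degree. Represent it by a point $t$ whose frame is given by an $F$-basis of $H^0(n(K_X+B+M))$. Every conjugate of $t$ over $F$ represents the same pair with the same map to $\PP^N$, so it is equivalent to $t$. Hence the class of $t$ is a non-empty constructible set defined over $F$. The classes are the fibres of one constructible set, so their closures have bounded degree in a fixed projective embedding of $T$. Cutting by general hyperplanes over $F$ gives a point of the class whose degree over $F$ is bounded.
\end{proof}

\subsection{Proofs of \ref{t-bnd} and \ref{c-spec}}

\begin{lem}\label{l-tc}
If $\mathrm{TC}(g)$ holds and the points of $T'$ have bounded degree, then $(\mathrm T_g)$ holds.
\end{lem}
\begin{proof}
Let $\tau\in G(\KK)$ have torsion specialisations. If $G$ is abelian, then after an isogeny and a product with elliptic curves we can assume it is principally polarised of dimension $g$. Spread everything out over a variety $T_1$ defined over a number field. The points over $T'$ have bounded degree. So the orders of the $\tau_t$ are bounded, by $\mathrm{TC}(g)$ or by finiteness of the roots of unity of bounded degree. A multiple of $\tau$ then vanishes on a dense set, hence identically.
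\end{proof}

\begin{proof}[Proof of Theorem \ref{t-bnd}]
Example \ref{e-cone} shows that (1) implies (2). Assume (2). Take the family of Lemma \ref{l-degree}, and let $T'$ be a set of representing points of bounded degree. By Noetherian induction we can assume that $T$ is a smooth variety in which $T'$ is dense, and we may shrink $T$.

By Lemma \ref{l-tc} and Theorem \ref{t-core}, the geometric generic fibre has a good minimal model $Y$. Let $f\colon Y\to Z$ be its ample model. Choose a multiple $m$ of $pq$ such that $m(K_Y+B_Y+M_Y)\sim f^*H$ with $H$ very ample. For almost all $t$, the variety $Z_t$ is the ample model of $K_{\mathcal X_t}+\mathcal B_t+\mathcal M_t$. So if $t$ represents $(X,B+M)$, then $X=Z_t$ and $m(K_X+B+M)\sim H_t$ is very ample. This proves (1).

Since (1) implies boundedness, the torsion conjecture implies that all the sets $\mathcal F_{glc}(d,p,v)_{\le e}$ are bounded. The converse follows from Example \ref{e-fano}.
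\end{proof}

\begin{proof}[Proof of Corollary \ref{c-spec}]
Part (3) follows from Lemma \ref{l-tc} and Theorem \ref{t-core}.

For (1) we can assume there are infinitely many good points. Take $G$ and $\tau$ from Theorem \ref{t-main}. After a finite base change, an isogeny and a projection, $G$ is $\Gm$, or a constant abelian variety, or an abelian scheme without constant part. In the first two cases $\tau$ is a non-constant map from the curve $T_1$, and the good points map to points of height zero. In the last case apply Silverman's theorem \cite[Theorem C]{S83}.

For (2), suppose the good points are dense in a non-empty open set $U\subseteq T(F)$, and apply Theorem \ref{t-main} to them. Shrinking $T$ and $U$, we can assume $T_1\to T$ is finite and $U$ is compact. The points over $U$ then lie in a compact subset of $T_1(F')$ for a finite extension $F'$ of $F$ over which $G$ and $\tau$ are defined.

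Over this compact set the torsion of $G_t(F')$ is bounded. This is clear for $\Gm$. For an abelian scheme, the zero section has a neighbourhood in $G(F')$ which meets each fibre in a torsion-free subgroup, and these subgroups have bounded index by compactness. So a multiple of $\tau$ vanishes on a Zariski dense set, a contradiction.
\end{proof}

\end{document}
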